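\documentclass[12pt, a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\ord}{\operatorname{ord}}

\title[Small cyclotomic numbers and class groups]{On small cyclotomic numbers and torsion in cyclotomic class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R18; secondary 11G50, 11R29}
\keywords{Cyclotomic fields, Weil height, relative class number}

\begin{document}

\begin{abstract}
We prove that a number field of degree $n$ containing the $N$-th roots of unity has at most $\exp(O(n(B+\log\log N)^2/\log N))$ elements of logarithmic Weil height at most $B$, with an absolute implied constant. As a consequence, we obtain an unconditional power saving over the class number for torsion in cyclotomic class groups: for fixed $m$, the $m$-torsion of the minus class group of $\QQ(\zeta_N)$ has order at most $(h_N^-)^{1-1/(32m^2)+o(1)}$. We also treat other highly ramified imaginary abelian fields, including all those of prime conductor and large degree. The proofs combine a determinant estimate, which produces a polynomial relation among any small positive proportion of the conjugates, with a separation estimate at the complex places.
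\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Cyclotomic integers with small conjugates are scarce. Following work of Robinson \cite{robinson} and Cassels \cite{cassels}, Loxton \cite{loxton} showed that those whose conjugates are bounded by a fixed constant are sums of boundedly many roots of unity. Bajpai, Das, Kedlaya, and Mello \cite{BDKM} recently arranged them into finitely many polynomial families. For questions about ideal classes one must allow denominators, and one must let the bound grow with the field. In this paper, we prove that small elements remain scarce in that setting, and we apply this to class groups.

We first fix some notation. Let $\zeta_N$ be a primitive $N$-th root of unity, and let $h$ be the absolute logarithmic Weil height. For a number field $L$, let $\Delta_L$ be the absolute value of its discriminant, and put
\[
S(L,B)=\{\alpha\in L : h(\alpha)\le B\}.
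\]
The standard uniform bound for this set is the following \cite{LM}.

\begin{theorem}[Loher--Masser]\label{T:LM}
For $L$ of degree $n\ge2$ and $B\ge0$, we have $\#S(L,B)=O(n(\log n)e^{2nB})$, with an absolute implied constant.
\end{theorem}

If $L$ is abelian and $B<(\log5)/12$, then $S(L,B)$ contains only zero and roots of unity, by Amoroso--Dvornicich \cite{AD}. Okazaki \cite{okazaki} has shown that the optimal threshold is $(\log 7)/12$. For large fixed $B$, the published estimates that we know for $\QQ(\zeta_N)$, such as those used in \cite{GSV}, are exponential in the degree. Our first result is subexponential, and it improves the order of the exponent in Theorem~\ref{T:LM} throughout the range $1\le B=o(\log N)$.

\begin{theorem}\label{T:count}
There is an absolute constant $C\ge1$ such that for every $N\ge16$, every number field $L$ of degree $n$ containing $\zeta_N$, and every $B\ge0$,
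\[
\log\#S(L,B)\le C\,n\,\frac{(B+\log\log N)^2}{\log N}.
\]
\end{theorem}

Nothing is assumed about the factorization of $N$ or about the extension $L/\QQ(\zeta_N)$. Thus the bound holds for $K(\zeta_N)$ uniformly in the number field $K$, and it also holds for ray class fields modulo $N$ and for $N$-division fields of elliptic curves.

Our main result concerns class groups. For a CM field $L$ with maximal real subfield $L^+$, let $\Cl^-(L)$ be the quotient of the class group $\Cl(L)$ by the image of $\Cl(L^+)$. For $L=\QQ(\zeta_N)$, the order of this group is the relative class number $h_N^-$, and
\begin{equation}\label{eq:hminus}
\log h_N^-\sim\tfrac14\log\Delta_L\sim\tfrac14\varphi(N)\log N\qquad(N\to\infty);
\end{equation}
see \cite[Chapter~4]{washington}. For a finite abelian group $G$, we write $G[m]$ for its $m$-torsion and $G^m$ for its subgroup of $m$-th powers.

\begin{theorem}\label{T:torsion}
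Fix an integer $m\ge2$ and a real number $\epsilon>0$. For all sufficiently large $N$, the field $L=\QQ(\zeta_N)$ satisfies
\[
\#\Cl^-(L)[m]\le (h_N^-)^{1-\frac1{32m^2}+\epsilon}
\qquad\text{and}\qquad
\#\Cl(L)[m]\le \#\Cl(L)\cdot\Delta_L^{-\frac1{128m^2}+\epsilon}.
\]
\end{theorem}

An equivalent form of the first inequality is that $\Cl^-(L)^m$ has order at least $\Delta_L^{1/(128m^2)-o(1)}$. We know of no earlier published result that saves a fixed power of $h_N^-$, even under the generalized Riemann hypothesis (GRH). For fields of fixed degree $n$, Ellenberg--Venkatesh \cite{EV} improve the bound $\Delta_L^{1/2+\epsilon}$ for $m$-torsion by a factor $\Delta_L^{1/(2m(n-1))}$ under GRH, and Bhargava et al.\ \cite{BSTTTZ} improve it by $\Delta_L^{1/(2n)}$ for $m=2$. For $\QQ(\zeta_N)$ these factors are smaller than $N$. The height gap, which Amoroso--Dvornicich \cite{AD,AD2} applied to class groups, leads to a saving of $\exp(c\,\varphi(N)/m)$, which is still $\Delta_L^{o(1)}$. Note also that by \eqref{eq:hminus}, the exponent of $\Delta_L$ to be beaten for the minus class group is $1/4$ rather than $1/2$.

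The proof of Theorem~\ref{T:count} has two ingredients. The first is that at a highly ramified prime, any set of embeddings of positive density contains many pairs which are $p$-adically close. A determinant argument, in the tradition of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}, turns this into a polynomial relation among those embeddings that holds on all of $S(L,B)$. (It may be compared with Silverman's inequality between heights and discriminants \cite{silverman}. That inequality loses a factor $n^n$, which makes it vacuous for cyclotomic fields, whereas our determinant has no such loss.) The second ingredient is that polynomials of moderate degree in the conjugates interpolate every function on $S(L,B)$. To deduce Theorem~\ref{T:torsion}, we follow Ellenberg's suggestion \cite{ellenberg}, developed by Frei--Widmer \cite{FW}, of bounding torsion by counting elements of small height rather than excluding them.

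Both arguments use the roots of unity only through the ramification they create, and we prove the results in that generality; see Theorem~\ref{T:general count} and Theorem~\ref{T:general torsion}. We count the elements of small height but do not classify them, so we do not obtain a height analogue of the families in \cite{BDKM}.

All of the constants arising from our arguments are effective. We discuss this, together with uniformity in $m$, in \S\ref{sec:effective}.

\section{Relations among conjugates}\label{sec:relations}

In this section and the next two, $L$ is a number field of degree $n$, $\Omega\subset\CC$ is its Galois closure, and $\Sigma$ is the set of the $n$ embeddings $L\to\Omega$. For each place $w$ of $\Omega$, let $|\cdot|_w$ extend one of the standard absolute values on $\QQ$, and put $n_w=[\Omega_w:\QQ_w]/[\Omega:\QQ]$. Let $\|\cdot\|_w$ be the Euclidean norm if $w$ is archimedean, and the maximum norm otherwise. For $\alpha\in L$, the quantity
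\[
h_2(\alpha)=\sum_w n_w\log\|(1,\sigma\alpha)\|_w
\]
is independent of $\sigma\in\Sigma$ and is at most $h(\alpha)+\frac12\log2$. We fix $B\ge0$ and write
\[
S=S(L,B),\qquad H=B+\tfrac12\log2,
\]
so that $h_2\le H$ on $S$. A polynomial in variables $X_\sigma$ ($\sigma\in\Sigma$) defines a function on $S$ through the substitution $X_\sigma=\sigma\alpha$. We call a polynomial \emph{multiaffine} if it has degree at most $1$ in each variable.

We measure ramification as follows. Here $\ord_p$ is the valuation on $\overline{\QQ}_p$ with $\ord_p(p)=1$.

\begin{definition}\label{def:admissible}
A pair $(D,\kappa)$ of positive real numbers is \emph{admissible} for $L$ if it has the form
\[
D=\sum_{p\in T}\delta_p\log p,\qquad
\kappa=\sum_{p\in T}\Bigl(\frac1{e_p}+\frac1{p-1}\Bigr)\log p,
\]
where $T$ is a finite set of primes, $\delta_p\ge0$, $e_p\ge1$, and the following holds. For every $p\in T$ and every place $v\mid p$ of $L$, the extension $L_v/\QQ_p$ has ramification index at least $e_p$, and its different has valuation $\ord_p$ at least $\delta_p$.
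\end{definition}

We first show that a large set of conjugates of a uniformizer cannot be spread out.

\begin{lemma}\label{L:eisenstein}
Let $F/\QQ_p$ be a finite unramified extension. Let $E\in F[z]$ be an Eisenstein polynomial of degree $e$ with roots $\pi_1,\dots,\pi_e$, and put $\delta=\ord_pE'(\pi_1)$ and $\lambda=\frac1e+\frac1{p-1}$.
\begin{enumerate}
\item[(a)] For $i\ne j$, we have $\ord_p(\pi_i-\pi_j)\le\lambda$.
\item[(b)] For any subset $A\subseteq\{1,\dots,e\}$ of size $a$,
\[
\sum_{(i,j)\in A^2,\ i\ne j}\ord_p(\pi_i-\pi_j)\ge\frac{\delta a^2}{e}-\lambda a.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is well known, but we include the argument. Write $E=\sum_r a_rz^r$ and $\pi_j=\pi_i(1+u)$ with $u\neq0$, and suppose that $\ord_pu>1/(p-1)$. Then $\ord_p((1+u)^r-1)=\ord_pr+\ord_pu$ for all $r\ge1$. In the sum
\[
0=E(\pi_j)-E(\pi_i)=\sum_{r=1}^e a_r\pi_i^r\bigl((1+u)^r-1\bigr),
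\]
the $r$-th term, if nonzero, therefore has valuation congruent to $\ord_pu+r/e$ modulo $\ZZ$. These valuations are distinct and the last term is nonzero, a contradiction.

To prove (b), take $0<t\le\lambda$. The condition $\ord_p(\pi_i-\pi_j)\ge t$ defines an equivalence relation on $\{1,\dots,e\}$. The Galois group of $E$ preserves this relation and acts transitively, so all classes have the same size $b(t)$. By the Cauchy--Schwarz inequality, at least $a^2b(t)/e$ pairs in $A^2$ are related, counting the diagonal. We integrate over $0<t\le\lambda$ and use (a) to get
\[
\lambda a+\sum_{(i,j)\in A^2,\ i\ne j}\ord_p(\pi_i-\pi_j)\ge\frac{a^2}e\int_0^\lambda b(t)\,dt.
\]
By (a) again, the integral equals $\lambda+\sum_{j\ne1}\ord_p(\pi_1-\pi_j)=\lambda+\delta$. This proves the claim.
\end{proof}

The next lemma converts closeness of embeddings into divisibility of a determinant. The same degeneration of a tensor product at colliding points underlies the fusion product of Feigin--Loktev \cite{FL}.

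\begin{lemma}\label{L:divisibility}
Let $R$ be a discrete valuation ring, and let $I$ be a set of size $d\ge1$ with an equivalence relation $\sim$. For $1\le r\le2^d$ and $\sigma\in I$, let $f_{r,\sigma},g_{r,\sigma}\in R[z]$ depend only on $r$ and on the class of $\sigma$. Let $M$ be the square matrix over $R[z_\sigma:\sigma\in I]$ with entries
\[
M_{r,J}=\prod_{\sigma\in J}f_{r,\sigma}(z_\sigma)\prod_{\sigma\in I\setminus J}g_{r,\sigma}(z_\sigma)
\qquad(1\le r\le2^d,\ J\subseteq I).
\]
Then $\det M$ is divisible by $\prod(z_\sigma-z_\tau)^{2^{d-2}}$, the product being over unordered pairs of distinct equivalent elements of $I$.
\end{lemma}

\begin{proof}
Fix such a pair $\{\sigma,\tau\}$. For each of the $2^{d-2}$ sets $J\subseteq I\setminus\{\sigma,\tau\}$, subtract column $J\cup\{\tau\}$ from column $J\cup\{\sigma\}$. The $r$-th entry of the new column is a multiple of
\[
f_{r,\sigma}(z_\sigma)g_{r,\sigma}(z_\tau)-g_{r,\sigma}(z_\sigma)f_{r,\sigma}(z_\tau),
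\]
and hence of $z_\sigma-z_\tau$. Thus $(z_\sigma-z_\tau)^{2^{d-2}}$ divides $\det M$. Different pairs give nonassociate prime elements of a unique factorization domain, so the product divides $\det M$ as well.
\end{proof}

We now combine these lemmas with the product formula.

\begin{theorem}\label{T:relations}
Let $(D,\kappa)$ be admissible for $L$, and put $\rho=(8H+\kappa)/D$. For every subset $I\subseteq\Sigma$ with $\#I>\rho n$, some nonzero multiaffine polynomial in $\Omega[X_\sigma:\sigma\in I]$ vanishes on $S$.
\end{theorem}

\begin{proof}
Put $d=\#I$ and suppose that there is no such polynomial. Then the vectors $(\prod_{\sigma\in J}\sigma\alpha)_{J\subseteq I}$ for $\alpha\in S$ span $\Omega^{2^d}$, so we can choose $\alpha_1,\dots,\alpha_{2^d}\in S$ with
\[
\Theta=\det\Bigl(\prod_{\sigma\in J}\sigma\alpha_r\Bigr)_{r,J}\ne0.
\]
Row $r$ of this matrix is the tensor product of the vectors $(1,\sigma\alpha_r)$ for $\sigma\in I$, so its norm at any place is the product of their norms. Hadamard's inequality and the ultrametric inequality give
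\begin{equation}\label{eq:trivial}
\log|\Theta|_w\le Y_w:=\sum_{r=1}^{2^d}\sum_{\sigma\in I}\log\|(1,\sigma\alpha_r)\|_w
\end{equation}
at every place $w$. Moreover, $\sum_wn_wY_w\le2^ddH$.

We improve \eqref{eq:trivial} when $w$ lies over a prime $p\in T$. For each place $v\mid p$ of $L$, let $F_v$ be the maximal unramified subextension of $L_v/\QQ_p$ and let $\pi_v$ be a uniformizer of $L_v$. The minimal polynomial $E_v$ of $\pi_v$ over $F_v$ is Eisenstein, we have $\mathcal O_{L_v}=\mathcal O_{F_v}[\pi_v]$, and $E_v'(\pi_v)$ generates the different of $L_v/\QQ_p$ \cite[Chapters~I and III]{serre}.

Each $\sigma\in\Sigma$ extends to a continuous embedding $L_v\to\Omega_w$ for a unique place $v=v(\sigma)$, and we set $\pi_\sigma=\sigma(\pi_{v(\sigma)})$. Write $\sigma\sim\tau$ if $v(\sigma)=v(\tau)$ and the two extensions agree on $F_{v(\sigma)}$. As $\tau$ runs over the class of $\sigma$, the elements $\pi_\tau$ run over the roots of $\sigma(E_{v(\sigma)})$. For a class $Z\subseteq\Sigma$, put $a_Z=\#(I\cap Z)$. The Cauchy--Schwarz inequality gives $\sum_Za_Z^2/\#Z\ge d^2/n$. Applying Lemma~\ref{L:eisenstein}(b) to each class, we thus obtain
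\begin{equation}\label{eq:pairs}
\sum_{\substack{(\sigma,\tau)\in I^2\\ \sigma\sim\tau,\ \sigma\ne\tau}}\ord_p(\pi_\sigma-\pi_\tau)
\ge G_p:=\frac{\delta_pd^2}n-\Bigl(\frac1{e_p}+\frac1{p-1}\Bigr)d.
\end{equation}

For each $r$ and $v$, choose $\beta_{r,v}\in L_v^\times$ such that the vector $(\beta_{r,v},\beta_{r,v}\alpha_r)$ has maximum norm $1$. Write
\[
\beta_{r,v}=g_{r,v}(\pi_v),\qquad \beta_{r,v}\alpha_r=f_{r,v}(\pi_v)\qquad\text{with } f_{r,v},g_{r,v}\in\mathcal O_{F_v}[z].
\]
The polynomials $f_{r,\sigma}=\sigma(f_{r,v(\sigma)})$ and $g_{r,\sigma}=\sigma(g_{r,v(\sigma)})$ satisfy the hypothesis of Lemma~\ref{L:divisibility} with $R=\mathcal O_{\Omega_w}$. At $z_\sigma=\pi_\sigma$, the matrix $M$ of that lemma becomes the matrix defining $\Theta$, with row $r$ multiplied by $\prod_{\sigma\in I}\sigma(\beta_{r,v(\sigma)})$. This scalar has absolute value $\prod_{\sigma\in I}\|(1,\sigma\alpha_r)\|_w^{-1}$. Since \eqref{eq:pairs} counts each unordered pair twice, the lemma yields
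\[
\log|\Theta|_w\le Y_w-2^{d-3}G_p\log p.
\]

We use this bound at the places over $T$ and \eqref{eq:trivial} elsewhere. As $\sum_{w\mid p}n_w=1$, the product formula gives
\[
0\le2^ddH-2^{d-3}\Bigl(\frac{Dd^2}n-\kappa d\Bigr).
\]
Hence $d\le\rho n$, contrary to assumption.
\end{proof}

\section{Separation at the complex places}

We next show that the points of $S$ impose independent conditions on polynomials of moderate degree. No ramification is needed here.

\begin{lemma}\label{L:separation}
Put $k=\lceil(16H+8)e^{4H}\rceil$. Then $\#S\le(k+1)^n$, and every function $S\to\CC$ is given by a complex polynomial of degree at most $k$ in each variable $X_\sigma$.
\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{eq:k}
\log(k+1)\le4H+\log(16H+10)<8H+4\le\tfrac12ke^{-4H}.
\end{equation}
For $\alpha\in S$ and $\sigma\in\Sigma$, let $x_{\alpha,\sigma}\in\CC^2$ be the unit vector $(1,\sigma\alpha)/\sqrt{1+|\sigma\alpha|^2}$, and put
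\[
u_\alpha=\bigotimes_{\sigma\in\Sigma}x_{\alpha,\sigma}^{\otimes k}.
\]
Up to a common nonzero scalar and repetitions, the coordinates of $u_\alpha$ are the values at $\alpha$ of the $(k+1)^n$ monomials of degree at most $k$ in each variable. In particular, the $u_\alpha$ lie in a space of dimension $(k+1)^n$.

Take distinct $\alpha,\beta\in S$ and put $t_\sigma=|\det(x_{\alpha,\sigma},x_{\beta,\sigma})|$. At every finite place $v$ of $L$, we have $|\alpha-\beta|_v\le\max(1,|\alpha|_v)\max(1,|\beta|_v)$. The product formula for $\alpha-\beta$ therefore gives
\[
\prod_{\sigma\in\Sigma}t_\sigma\ge e^{-n(h_2(\alpha)+h_2(\beta))}\ge e^{-2nH}.
\]
By the inequality of arithmetic and geometric means, $\sum_\sigma t_\sigma^2\ge ne^{-4H}$. Since $|\langle x_{\alpha,\sigma},x_{\beta,\sigma}\rangle|^2=1-t_\sigma^2$, we deduce from \eqref{eq:k} that
\[
|\langle u_\alpha,u_\beta\rangle|=\prod_\sigma(1-t_\sigma^2)^{k/2}
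\le\exp\bigl(-\tfrac12kne^{-4H}\bigr)<(k+1)^{-n}.
\]

It follows that any collection of at most $(k+1)^n+1$ of the unit vectors $u_\alpha$ has a strictly diagonally dominant Gram matrix, and so is linearly independent. Comparing with the dimension, we get $\#S\le(k+1)^n$, and then all of the $u_\alpha$ are linearly independent. The matrix of values of the monomials on $S$ thus has rank $\#S$, as required.
\end{proof}

\section{Counting}

Using the last two sections, we now prove Theorem~\ref{T:count}. The link between them is a variant of the standard monomial proof of the Sauer--Shelah lemma (compare \cite{ARS}).

\begin{lemma}\label{L:monomials}
Let $d$ be an integer with $0\le d\le n$. Suppose that for every $I\subseteq\Sigma$ with $\#I>d$, some nonzero multiaffine polynomial $F_I$ in the variables $X_\sigma$ \textup{(}$\sigma\in I$\textup{)} vanishes on $S$. Then the functions on $S$ given by complex polynomials of total degree at most $q$ form a space of dimension at most $\binom nd\binom{q+d}d$.
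\end{lemma}

\begin{proof}
Order the monomials first by total degree and then lexicographically. Let $\mu$ be a monomial whose variables are indexed by a set $I$ of size greater than $d$. The leading monomial $\nu$ of $F_I$ is a squarefree product of some of these variables, so it divides $\mu$. The polynomial $(\mu/\nu)F_I$ vanishes on $S$ and has leading monomial $\mu$. Hence $\mu$ agrees on $S$ with a linear combination of smaller monomials.

By induction, the space in question is spanned by monomials of degree at most $q$ which involve at most $d$ variables. There are at most $\binom nd\binom{q+d}d$ of these.
\end{proof}

\begin{theorem}\label{T:general count}
Let $L$ be a number field of degree $n$ and let $(D,\kappa)$ be admissible for $L$. For $B\ge0$, put $H=B+\frac12\log2$ and $\rho=(8H+\kappa)/D$. If $\rho\le1$, then
\[
\log\#S(L,B)\le\rho n\Bigl(4H+\log\bigl(240(H+1)\bigr)+2\log\frac1\rho\Bigr).
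\]
\end{theorem}

\begin{proof}
With $k$ as in Lemma~\ref{L:separation}, every function on $S$ is given by a polynomial of total degree at most $nk$. By Theorem~\ref{T:relations}, Lemma~\ref{L:monomials} applies with $d=\lfloor\rho n\rfloor$. Recall that $\binom ad\le(ea/y)^y$ whenever $d\le y\le a$ and $y>0$. Taking $y=\rho n$, we get
\[
\#S\le\binom nd\binom{2nk}d\le\Bigl(\frac{2e^2k}{\rho^2}\Bigr)^{\rho n}.
\]
Finally, $2e^2k\le2e^2(16H+9)e^{4H}\le240(H+1)e^{4H}$.
\end{proof}

For class groups we will use the following form of the estimate.

\begin{cor}\label{C:power range}
For every $\epsilon>0$ there exists $\eta>0$ with the following property. If $(D,\kappa)$ is admissible for a number field $L$ of degree $n$ and $\kappa+1\le\eta D$, then
\[
\log\#S(L,\theta D)\le(32\theta^2+\epsilon)nD\qquad(0\le\theta\le1/9).
\]
\end{cor}

\begin{proof}
Take $\eta\le1/27$ and $B=\theta D$. Then $D\ge1/\eta$, $H\le D$, and $\rho\le8\theta+3\eta\le1$. Since $\rho\log(1/\rho)\le1$, Theorem~\ref{T:general count} gives
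\[
\frac{\log\#S(L,\theta D)}{nD}\le(8\theta+3\eta)\Bigl(4\theta+\frac{2+\log(480D)}D\Bigr)+\frac2D.
\]
The right side tends to $32\theta^2$ as $\eta\to0$, uniformly in $\theta$ and in $D\ge1/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:count}]
We have
\begin{equation}\label{eq:s}
s(N):=\sum_{p\mid N}\frac{\log p}{p-1}=O(\log\log N),
\end{equation}
since the primes $p\le\log N$ contribute $O(\log\log N)$ by Mertens's estimate and the others contribute $O(1)$.

If $p^a$ exactly divides $N$ with $a\ge1$, then $\QQ_p(\zeta_N)/\QQ_p$ has ramification index at least $p-1$ and different of valuation $a-1/(p-1)$. Neither quantity decreases in an extension. Hence for $N$ larger than an absolute constant, the pair
\[
(D,\kappa)=(\log N-s(N),\,2s(N))
\]
is admissible for $L$ and satisfies $\frac12\log N\le D\le\log N$.

Put $B'=B+\log\log N$, so that $B'\ge B+1$. Then $\rho=O(B'/\log N)$, and $1/\rho\le\log N$ because $8H>1$. If $\rho\le1$, Theorem~\ref{T:general count} gives $\log\#S=O(\rho nB')=O(nB'^2/\log N)$.

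If instead $\rho>1$, or if $N$ is below the absolute constant above, then $\log N=O(B')$. In these cases Lemma~\ref{L:separation} gives $\log\#S=O(nB')=O(nB'^2/\log N)$.
\end{proof}

\begin{remark}
The exponent in Theorem~\ref{T:count} has the correct order when $L=\QQ(\zeta_N)$ and $B=2\log N$. Indeed, the $N^n$ numbers $\sum_{i=0}^{n-1}a_i\zeta_N^i$ with integers $0\le a_i<N$ all have height at most $2\log N$. We do not expect the theorem to be sharp for bounded $B$.
\end{remark}

\section{Torsion in class groups}\label{sec:class groups}

Throughout this section, $L$ is an imaginary abelian field of degree $n$ and conductor $N$. We prove the following result, which implies Theorem~\ref{T:torsion}. Its hypotheses also hold whenever $N$ is prime and $n$ is large, since the only ramification index is then equal to $n$.

\begin{theorem}\label{T:general torsion}
For every integer $m\ge1$ and every $\epsilon>0$, there exists $\eta>0$ with the following property. Let $e_p$ be the ramification index of $p$ in $L$. If
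\[
n\ge\frac1\eta\qquad\text{and}\qquad\sum_{p\mid N}\frac{\log p}{e_p}\le\eta\log N,
\]
then $\#\Cl^-(L)^m\ge\Delta_L^{\frac1{128m^2}-\epsilon}$.
\end{theorem}

We will produce many distinct classes from products of split primes. Because the degree is large, any fixed power of $N$ is a very small power of $\Delta_L$, so Linnik's theorem supplies enough primes without GRH. We use it in the following form \cite[Corollary~18.8]{IK}: there is an absolute constant $A_0$ such that for $N$ sufficiently large and $x\ge N^{A_0}$,
\[
\sum_{r\le x,\ r\equiv1\ (\mathrm{mod}\ N)}\Lambda(r)\gg\frac{x}{\varphi(N)\sqrt N}.
\]
Fix $A\ge\max(A_0,6)$, put $x=N^A$, and let $P$ be the set of primes $p\le x$ with $p\equiv1\pmod N$. Proper prime powers contribute $O(x^{1/2}\log x)$ to the sum above, so $\#P\ge x/N^2$ once $N$ is large in terms of $A$. For such $N$ and $1\le t\le N$, we have
\begin{equation}\label{eq:supply}
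\binom{\#P}t\ge\Bigl(\frac{\#P}t\Bigr)^t\ge x^{(1-3/A)t}.
\end{equation}

Each $p\in P$ splits completely in $L$; choose one prime ideal $\mathfrak p_p$ above it. For $U\subseteq P$, let $\Phi(U)\in\Cl^-(L)^m$ be the class of $\prod_{p\in U}\mathfrak p_p^m$. Coincidences among these classes give elements of small height, by a construction used in \cite{AD,AD2}.

\begin{lemma}\label{L:collision}
For $j\ge0$, the number of ordered pairs $(U,V)$ of disjoint subsets of $P$, each of size at most $j$, with $\Phi(U)=\Phi(V)$ is at most
\[
\#S\Bigl(L,\frac{2mj\log x}n\Bigr).
\]
\end{lemma}

\begin{proof}
Given such a pair, put $\mathfrak a=\prod_{p\in U}\mathfrak p_p$ and $\mathfrak b=\prod_{p\in V}\mathfrak p_p$. Then $(\mathfrak a/\mathfrak b)^m=\gamma\mathfrak c$ for some $\gamma\in L^\times$ and some fractional ideal $\mathfrak c$ extended from $L^+$. Since $\mathfrak c$ is fixed by complex conjugation, the element $\alpha=\gamma/\overline\gamma$ generates the ideal
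\[
(\mathfrak a\overline{\mathfrak b})^m(\overline{\mathfrak a}\mathfrak b)^{-m}.
\]
As $L$ is a CM field, every conjugate of $\alpha$ has absolute value $1$. Therefore
\[
h(\alpha)\le\frac mn\log\operatorname{Norm}(\overline{\mathfrak a}\mathfrak b)\le\frac{2mj\log x}n.
\]
For $p\in P$ we have $\mathfrak p_p\ne\overline{\mathfrak p}_p$. Hence the valuation of $\alpha$ at $\mathfrak p_p$ is $m$ if $p\in U$, is $-m$ if $p\in V$, and is $0$ otherwise. Thus $\alpha$ determines $(U,V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:general torsion}]
Put $\theta=1/(128m^2)$ and fix $A\ge\max(A_0,6)$ with $6\theta/A<\epsilon/2$. In this proof, $o(1)$ denotes a quantity tending to $0$ as $\eta\to0$, uniformly in $L$. Note that $N>n\ge1/\eta$.

Put $D=\frac1n\log\Delta_L$. For each $p\mid N$, the characters of $L$ whose conductor has smaller $p$-part than $N$ form a proper subgroup of the character group of $L$. The conductor--discriminant formula thus gives
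\[
\tfrac12\log N\le D\le\log N.
\]
Since $L/\QQ$ is Galois, all places over a given prime have the same ramification index and the same valuation of the different. Taking these values in Definition~\ref{def:admissible}, with $T$ the set of primes dividing $N$, we obtain an admissible pair $(D,\kappa)$ with $\kappa\le\eta\log N+s(N)$. By \eqref{eq:s}, we have $(\kappa+1)/D=o(1)$, so Corollary~\ref{C:power range} applies with an error term $o(1)$.

Let $t=\lfloor\theta nD/\log x\rfloor$. Since $\log x\le2AD$, we have
\begin{equation}\label{eq:t}
t\log x=(\theta-o(1))nD,
\end{equation}
and $1\le t\le n$ for small $\eta$. For $0\le j\le t$, put $u=j\log x/(nD)$. Then $u\le\theta$, so $2mu\le1/9$ and $128m^2u^2\le u$. Corollary~\ref{C:power range} gives, uniformly in $j$,
\begin{equation}\label{eq:few}
\log\#S\Bigl(L,\frac{2mj\log x}n\Bigr)\le(128m^2u^2+o(1))nD\le j\log x+o(nD).
\end{equation}

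Let $Q$ be the number of ordered pairs $(U,V)$ of $t$-element subsets of $P$ with $\Phi(U)=\Phi(V)$. Such a pair is determined by $U\cap V$ together with the disjoint pair $(U\setminus V,V\setminus U)$, whose members again have the same image under $\Phi$. If $\#(U\setminus V)=j$, there are at most $x^{t-j}$ choices for the intersection. By Lemma~\ref{L:collision} and \eqref{eq:few}, there are at most $x^je^{o(nD)}$ choices for the disjoint pair. Summing over $j$ and using $t+1=e^{o(nD)}$, we find that
\[
Q\le x^te^{o(nD)}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:supply},
\[
\#\Cl^-(L)^m\ge\frac1Q\binom{\#P}t^2\ge x^{(1-6/A)t}e^{-o(nD)}.
\]
By \eqref{eq:t}, the right side is $\Delta_L^{\theta(1-6/A)-o(1)}$, which is at least $\Delta_L^{\theta-\epsilon}$ for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:torsion}]
We may assume that $N\not\equiv2\pmod4$, so that $N$ is the conductor of $L=\QQ(\zeta_N)$. Then $e_p\ge p-1$ for $p\mid N$. By \eqref{eq:s}, the hypotheses of Theorem~\ref{T:general torsion} hold for any given $\eta$ once $N$ is large.

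Every finite abelian group $G$ satisfies $\#G[m]=\#G/\#G^m$. Taking $G=\Cl^-(L)$ and using \eqref{eq:hminus} gives the first inequality. Taking $G=\Cl(L)$ gives the second, because $\Cl(L)^m$ surjects onto $\Cl^-(L)^m$.
\end{proof}

\begin{remark}
The case $m=1$ of the proof also has content. It shows unconditionally that for every $\epsilon>0$ there is an $A$ such that, for large $N$, the prime ideals of norm at most $N^A$ generate a subgroup of $\Cl^-(\QQ(\zeta_N))$ of order at least $(h_N^-)^{1/32-\epsilon}$.
\end{remark}

\section{Remarks on effectivity}\label{sec:effective}

Theorem~\ref{T:general count} is explicit, so the constant $C$ in Theorem~\ref{T:count} is computable. The only further analytic input to Theorem~\ref{T:general torsion} is Linnik's theorem, which is effective. Hence $\eta$ can be computed from $m$ and $\epsilon$, regardless of any exceptional zeros of Dirichlet $L$-functions.

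At the cost of the numerical constant, we can also let $m$ grow with $N$.

\begin{theorem}
There is an effectively computable absolute constant $c>0$ such that for all $N\ge1/c$ and all integers $m$ with $1\le m\le c\log N/\log\log N$,
\[
\log\#\Cl^-(\QQ(\zeta_N))^m\ge\frac{c\,\varphi(N)\log N}{m^2}.
\]
\end{theorem}

\begin{proof}
Put $L=\QQ(\zeta_N)$ and $n=\varphi(N)$. We use the notation of \S\ref{sec:class groups} with $A=\max(A_0,6)$; both \eqref{eq:supply} and Lemma~\ref{L:collision} remain valid if $N\equiv2\pmod 4$. Set
\[
c_1=\frac1{64C},\qquad B=\frac{c_1\log N}m,\qquad
t=\Bigl\lfloor\frac{nB}{2m\log x}\Bigr\rfloor=\Bigl\lfloor\frac{c_1n}{2Am^2}\Bigr\rfloor.
\]
If $c$ is small enough, then $B\ge\log\log N$ and $1\le t\le N$. Hence $t\log x\ge nB/(4m)$, and by \eqref{eq:supply} the set $P$ has at least $\exp(nB/(8m))$ subsets of size $t$.

For a fixed $U$, a set $V$ is determined by $(U\setminus V,V\setminus U)$. By Lemma~\ref{L:collision}, at most $\#S(L,B)$ subsets of size $t$ therefore have the same image under $\Phi$. Theorem~\ref{T:count} gives
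\[
\log\#S(L,B)\le\frac{4CnB^2}{\log N}=\frac{nB}{16m}.
\]
Thus $\Phi$ takes at least $\exp(nB/(16m))=\exp(c_1n\log N/(16m^2))$ values, and the claim follows for $c\le c_1/16$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} F.~Amoroso and R.~Dvornicich. A lower bound for the height in abelian extensions. \emph{J. Number Theory}, 80:260--272, 2000.

\bibitem{AD2} F.~Amoroso and R.~Dvornicich. Lower bounds for the height and size of the ideal class group in CM-fields. \emph{Monatsh. Math.}, 138:85--94, 2003.

\bibitem{ARS} R.~P. Anstee, L.~R\'onyai, and A.~Sali. Shattering news. \emph{Graphs Combin.}, 18:59--73, 2002.

\bibitem{BDKM} J.~Bajpai, S.~Das, K.~S. Kedlaya, and J.~Mello. On the classification of small cyclotomic integers. arXiv:2609.05853, 2026.

\bibitem{BSTTTZ} M.~Bhargava, A.~Shankar, T.~Taniguchi, F.~Thorne, J.~Tsimerman, and Y.~Zhao. Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves. \emph{J. Amer. Math. Soc.}, 33:1087--1099, 2020.

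\bibitem{BP} E.~Bombieri and J.~Pila. The number of integral points on arcs and ovals. \emph{Duke Math. J.}, 59:337--357, 1989.

\bibitem{cassels} J.~W.~S. Cassels. On a conjecture of R.~M. Robinson about sums of roots of unity. \emph{J. Reine Angew. Math.}, 238:112--131, 1969.

\bibitem{ellenberg} J.~S. Ellenberg. Points of low height on $\mathbb P^1$ over number fields and bounds for torsion in class groups. In \emph{Computational Arithmetic Geometry}, Contemp. Math. 463, pages 45--48. Amer. Math. Soc., 2008.

\bibitem{EV} J.~S. Ellenberg and A.~Venkatesh. Reflection principles and bounds for class group torsion. \emph{Int. Math. Res. Not.}, Art. ID rnm002, 2007.

\bibitem{FL} B.~Feigin and S.~Loktev. On generalized Kostka polynomials and the quantum Verlinde rule. \emph{Amer. Math. Soc. Transl. Ser. 2}, 194:61--79, 1999.

\bibitem{FW} C.~Frei and M.~Widmer. Averages and higher moments for the $\ell$-torsion in class groups. \emph{Math. Ann.}, 379:1205--1229, 2021.

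\bibitem{GSV} N.~Gargava, V.~Serban, and M.~Viazovska. Moments of the number of points in a bounded set for number field lattices. arXiv:2308.15275, 2023.

\bibitem{HB} D.~R. Heath-Brown. The density of rational points on curves and surfaces. \emph{Ann. of Math. (2)}, 155:553--595, 2002.

\bibitem{IK} H.~Iwaniec and E.~Kowalski. \emph{Analytic Number Theory}. Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{LM} T.~Loher and D.~Masser. Uniformly counting points of bounded height. \emph{Acta Arith.}, 113:277--297, 2004.

\bibitem{loxton} J.~H. Loxton. On the maximum modulus of cyclotomic integers. \emph{Acta Arith.}, 22:69--85, 1972.

\bibitem{okazaki} M.~Okazaki. The Northcott number of $\QQ^{\mathrm{ab}}\setminus\mu$. arXiv:2612.16317, 2026.

\bibitem{robinson} R.~M. Robinson. Some conjectures about cyclotomic integers. \emph{Math. Comp.}, 19:210--217, 1965.

\bibitem{serre} J.-P. Serre. \emph{Local Fields}. Grad. Texts in Math. 67. Springer, 1979.

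\bibitem{silverman} J.~H. Silverman. Lower bounds for height functions. \emph{Duke Math. J.}, 51:395--403, 1984.

\bibitem{washington} L.~C. Washington. \emph{Introduction to Cyclotomic Fields}. Grad. Texts in Math. 83. Springer, second edition, 1997.

\end{thebibliography}

\end{document}
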